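\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\calL}{\mathcal L}

\begin{document}

\title{The strong Heegaard gradient is always zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed hyperbolic $3$--manifold has finite covers with strongly irreducible Heegaard splittings whose genus is an arbitrarily small fraction of the degree. Thus Lackenby's strong Heegaard gradient conjecture is false for every manifold to which it applies. Each of our covers also has strongly irreducible splittings of arbitrarily large genus.

As part of the proof we show that an open book with connected binding gives a strongly irreducible splitting as soon as its fractional Dehn twist coefficient exceeds $1$ in absolute value.
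\end{abstract}

\maketitle

\section{Introduction}

One way to find an incompressible surface in a $3$--manifold is to look at the disc sets of a Heegaard splitting. Casson and Gordon \cite{CG} proved that an irreducible splitting which is not strongly irreducible produces such a surface. For splittings of larger distance, Sisto \cite{Sisto} gave a criterion in terms of subsurface projections. Lackenby \cite{Lackenby} proposed to apply the theorem of Casson and Gordon in finite covers, the expectation being that a splitting whose genus is small compared to the degree cannot be strongly irreducible.

(A splitting is \emph{strongly irreducible} if every meridian of one handlebody meets every meridian of the other. Let $\chi^{sh}_-(M)$ be the least value of $-\chi(\Sigma)$ over the strongly irreducible Heegaard surfaces $\Sigma$ of $M$, or $\infty$ if there are none. The \emph{strong Heegaard gradient} of $M$ is $\liminf \chi^{sh}_-(M_i)/D_i$, where $M_i\to M$ runs over the finite covers and $D_i$ is the degree.)

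The \emph{strong Heegaard gradient conjecture} of \cite{Lackenby} asserts that this number is positive for every closed orientable hyperbolic $3$--manifold. We prove that it never is.

\begin{thm}\label{thm:main}
Let $M$ be a closed oriented hyperbolic $3$--manifold and let $\epsilon>0$. Then there is a finite cover $M'\to M$, of degree $D$ say, such that:
\begin{itemize}
\item $M'$ has an open book with connected binding and fractional Dehn twist coefficient $\pm2$,
\item the Heegaard splitting given by this open book is strongly irreducible and has genus at most $\epsilon D$,
\item $M'$ also has strongly irreducible splittings of arbitrarily large genus.
\end{itemize}
\end{thm}

Alternating the theorem with residual finiteness gives the following.

\begin{cor}
Every closed oriented hyperbolic $3$--manifold has strong Heegaard gradient zero. In fact $\chi^{sh}_-(M_i)/D_i\to0$ along a tower of finite covers whose injectivity radius tends to infinity.
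\end{cor}

The previous evidence pointed the other way. Lackenby proved that $\chi^{sh}_-$ grows linearly in the congruence covers of an arithmetic manifold, and also in the cyclic covers dual to a fibration, even though the latter have bounded Heegaard genus (see also \cite{BS}). He showed that the conjecture, together with the Lubotzky--Sarnak conjecture, implies the virtual Haken conjecture. The last two, as well as Lackenby's conjecture on the ordinary Heegaard gradient, now follow from Agol's theorem \cite{Agol}. We use that theorem to refute the strong version. Our covers are not claimed to be regular, and we do not decide what happens if only regular covers are allowed.

As for the third item, a non-Haken manifold has only finitely many irreducible splittings \cite{Li}. Manifolds with strongly irreducible splittings of unbounded genus were first found by Casson and Gordon, see \cite{MoriahSchultens,MSS}. The theorem shows that this happens in every commensurability class of closed hyperbolic $3$--manifolds. Like the earlier examples, our families have the form $H+nK$ studied in \cite{MSS}.

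Strong irreducibility comes from a criterion that only involves a neighbourhood of the binding (Theorem \ref{thm:criterion}). To apply it, we start from the suspension flow of a fibration and reverse the flow in a few long thin tubes. This creates a closed orbit with negative eigenvalues which bounds a subsurface of a fibre, and that orbit is the binding. The change is confined to a compact part of an infinite cover. In a deep finite cover the page is therefore, up to a bounded error, the fibre of a fibration of small genus.

\section{Twisted open books}

\subsection{Background and conventions}
All manifolds are oriented. We rely on the following results.

\begin{thm}\label{thm:background}
Let $M$ be a closed hyperbolic $3$--manifold.
\begin{enumerate}
\item \cite{Agol} Some finite cover of $M$ fibres over the circle and has $b_1\geq2$.\label{item:fibre}
\item \cite{Agol,Scott} If $N\to M$ is a cover with $\pi_1(N)$ finitely generated, then every compact subset of $N$ embeds in an intermediate finite cover of $M$. The same holds for covers of closed surfaces.\label{item:lerf}
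\item \cite{ScottSwarup} If $M$ fibres with fibre $F$, then finitely generated subgroups of infinite index in $\pi_1(F)$ are convex cocompact.\label{item:ss}
\item \cite{KM}, see also \cite{BW}. Any two points of $\partial\mathbb H^3$ are separated by the limit circle of a closed quasi-Fuchsian surface subgroup of $\pi_1(M)$.\label{item:km}
\end{enumerate}
\end{thm}

Consider an open book whose binding $K$ is a knot and whose page $P$ has $\chi(P)<0$. Let $X$ be the exterior of $K$, let $\mu$ be the meridian and let $\lambda=\partial P$. Two pages $P_0,P_1$ form a Heegaard surface, and each of the two handlebodies is a product $P\times[0,1]$.

Fix a boundary line $L$ of the universal cover $\tilde P$, and let $\calL$ be the set of all the other boundary lines. The cyclic order on the boundary lines induces a linear order on $\calL$. The peripheral subgroup $\langle\lambda,\mu\rangle<\pi_1(X)$ that stabilises $L$ acts on $\calL$ preserving this order. We orient $L$ and $\calL$ so that $\lambda$ is increasing on both. Translation number gives a homomorphism $\tau:\langle\lambda,\mu\rangle\to\R$, normalised by $\tau(\lambda)=1$. The \emph{fractional Dehn twist coefficient} is $\tau(\mu)$, up to a sign that will not matter, see \cite{HKM}.

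\subsection{A criterion for strong irreducibility}

Let $m$ be a meridian of one of the handlebodies, in minimal position with $K$. Pages are $\pi_1$--injective in the handlebody, so $m$ meets $K$, and it consists of essential arcs lying alternately in $P_0$ and $P_1$. Identify both pages with $P$ using the product structure of this handlebody. If $x\in L$ lies over a point of $m\cap K$, let $\ell_i(x)\in\calL$ be the line at which the lift of the arc of $m\cap P_i$ starting at $x$ ends.

The next lemma is a directed relative of the results on discs in $I$--bundles in \cite[Lemma 12.20]{MasurSchleimer} and \cite[Lemma 2.4, Corollary 2.5]{Sisto}. As in \cite{Sisto}, the point is that a certain concatenation of arcs cannot close up in $\tilde P$.

\begin{lemma}\label{lem:zigzag}
There are $x$ and $x'$ with $\ell_1(x)\leq\ell_0(x)$ and $\ell_1(x')\geq\ell_0(x')$.
\end{lemma}

\begin{proof}
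The projection of $m$ to $P$ is null-homotopic. A lift of it is therefore a loop, which visits a periodic sequence $(L_j)$ of boundary lines with $L_j\neq L_{j+1}$. Suppose that $\ell_1>\ell_0$ at all points, or that $\ell_1<\ell_0$ at all points. Since the arcs alternate between the pages, the triples $(L_{j-1},L_j,L_{j+1})$ consist of distinct lines and have alternating cyclic orientations. This means that $\{L_j,L_{j+1}\}$ separates $L_{j-1}$ from $L_{j+2}$. Let $I_j$ be the cyclic interval between $L_j$ and $L_{j+1}$ that contains $L_{j+2}$. Then $I_{j+1}\subsetneq I_j$ for all $j$, which contradicts periodicity.
\end{proof}

The following is a quantitative form, for open books, of the twisting theorem of Casson and Gordon \cite[Appendix]{MoriahSchultens}. Compare \cite{Sedgwick} for Seifert manifolds.

\begin{thm}\label{thm:criterion}
If the binding is connected and $|\tau(\mu)|>1$, then the Heegaard surface $P_0\cup P_1$ is strongly irreducible.
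\end{thm}

\begin{proof}
Suppose that $m,m'$ are disjoint meridians on opposite sides. We may take both in minimal position with $K$. Define $\ell_0,\ell_1$ for both curves using the handlebody of $m$. The two product structures differ by the monodromy, which acts on $\calL$ as $\phi=\mu^{\pm1}$. Assume that $\tau(\phi)>1$. The case $\tau(\phi)<-1$ is obtained by reversing all inequalities and inverting $\lambda$. We then have $\phi\ell>\lambda\ell$ for every $\ell\in\calL$.

By Lemma \ref{lem:zigzag} there are $x\in L$ over $m$ and $y\in L$ over $m'$ with $\ell_1(x)\leq\ell_0(x)$ and $\ell_1(y)\geq\phi\ell_0(y)$. Translating $y$ by a power of $\lambda$, we can arrange that $y<x<\lambda y$. Disjoint arcs leaving $L$ end in the same weak order as they start. Hence
$$\ell_1(y)\leq\ell_1(x)\leq\ell_0(x)\leq\lambda\ell_0(y)<\phi\ell_0(y)\leq\ell_1(y),$$
which is absurd.
\end{proof}

\subsection{Reading the coefficient off a closed surface}

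\begin{lemma}\label{lem:slope}
Suppose that $X$ carries a flow that is tangent to $\partial X$ and transverse to the pages. Let $S\subseteq X$ be a closed embedded $\pi_1$--injective surface of genus at least $2$, transverse to the flow. If a nontrivial $d\in\langle\lambda,\mu\rangle$ is homotopic into $S$, then $\tau(d)=0$.
\end{lemma}

\begin{proof}
The orbit space of the lifted flow on $\tilde X$ is $\tilde P$, and $\pi_1(X)$ acts on it. Let $\tilde S$ be a $d$--invariant lift of $S$. It separates $\tilde X$ and is transverse to the flow, so it meets each orbit at most once. Thus $\tilde S$ embeds equivariantly as an open subset of the interior of $\tilde P$.

The kernel of the fibration class on $\pi_1(S)$ is a nontrivial normal subgroup. So it contains an element $h$ whose axis $E\subseteq\tilde S$, for a hyperbolic metric on $S$, crosses the axis of $d$. For large $j$, the line $E$ separates $d^{-j}E$ from $d^jE$ in $\tilde S$. Since $h\in\pi_1(P)$, these three lines are proper in $\tilde P$, and the same separation holds there.

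Let $U$ be the side of $E$ in $\tilde P$ that does not contain $L$. After possibly changing the sign of $j$, we have $d^jU\subseteq U$. The element $h$ does not commute with $d$, so it is not a power of $\lambda$. Hence the boundary lines in $U$ form a nonempty bounded subset of $\calL$. So $d^j$ has a bounded forward orbit, and $\tau(d)=0$.
\end{proof}

\section{A local model}

\subsection{Sutured manifolds and flows}\label{subsec:sutured}
Vector fields are Lipschitz and nowhere zero. A sutured manifold $Q$ \cite{Gabai} is \emph{adapted} to a vector field if orbits enter through $R_-(Q)$, leave through $R_+(Q)$, and run along the suture annuli from $R_-$ to $R_+$. An \emph{excursion} from $Q$ is an orbit segment that meets $Q$ exactly in its endpoints.

Suppose that decomposing $Q$ along a surface $T$ yields $Q'$. One recovers $Q$ by joining the two copies of $T$ in $\partial Q'$ with a flow box $T\times[0,1]$, and then tilting the side walls of the box slightly to make them transverse. The tilting can be done so that no orbit leaves and re-enters near the walls. In this way a vector field adapted to $Q'$ extends to one adapted to $Q$. Orbit segments in $Q-Q'$ have bounded duration, and every excursion from $Q'$ in $Q$ runs through the box.

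A cohomology class \emph{grows} on a subset of a compact manifold if there are $c,C>0$ such that a closed form representing it has integral at least $ct-C$ over each orbit segment of duration $t$ in that subset. We need a relative version of the cross-section theorem of Schwartzman and Fried \cite{Schwartzman,Fried}. The proof follows Sullivan's method \cite{Sullivan}.

\begin{lemma}\label{lem:section}
Let $v$ be a vector field on a compact manifold $N$, tangent to $\partial N$. Let $V$ be empty, or a connected adapted sutured manifold in the interior of $N$. Suppose that $\omega\in H^1(N;\Z)$ vanishes on $V$, grows on $N-V$, and is positive on each excursion from $V$ (closed up inside $V$). Then $\omega$ is represented by a map $p:N\to\R/\Z$ with $p(V)\subseteq[-\frac14,\frac14]$ and $dp(v)>0$ on $N-\mathring V$.
\end{lemma}

\begin{proof}
Choose a representative $p_0$ that maps $V$ into $[-\frac14,\frac14]$, maps $R_\pm(V)$ to $\pm\frac14$, and has $dp_0(v)>0$ along $\partial V$. We look for $p=p_0+g$, with $g$ supported away from $V$. If there is no such $g$, the Hahn--Banach theorem gives a nonzero finite measure $\nu$ on $N-\mathring V$ such that $\int dg(v)\,d\nu=0$ for all $g$ supported away from $V$, and $\int dp_0(v)\,d\nu\leq0$.

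The first condition says that $\nu$ is flow-invariant on $N-V$. Being finite, $\nu$ is then the sum of a measure on $\partial V$, a superposition of excursions, and an invariant measure carried by orbits that miss $V$. Each nonzero summand gives $dp_0(v)$ a positive integral. For the first this holds by the choice of $p_0$, for the second because every excursion contributes at least $\frac12$, and for the third by growth. This is a contradiction.
\end{proof}

\subsection{Positive pairs}
From now on, $V$ denotes the sutured solid torus with two sutures, each winding twice around the core $K$. We regard it as an adapted neighbourhood of a hyperbolic closed orbit $K$ with negative eigenvalues. The orbit can be chosen to run in either direction.

If $V\subseteq N$, let $N_K$ be the manifold obtained by blowing up $K$ to a boundary torus. The flow extends to this torus, where its closed orbits are parallel to the sutures. Call their class $d$. A class in $H^1(V_K)$ that is positive on $d$ grows on $V_K$.

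\begin{defn}
Let $\omega\in H^1(N;\Z)$ vanish on $V$, and let $\zeta\in H^1(N_K;\Z)$ satisfy $\zeta(\mu)=\pm1$ and $\zeta(d)=1$. The pair $(\omega,\zeta)$ is \emph{positive} on $N$ if
\begin{enumerate}
\item $\omega+\zeta$ grows on $N_K$, and
\item $\omega$ grows on $N-V$ and is positive on every excursion from $V$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:inherit}
Let $V\subseteq N'\subseteq N$, with $N'$ adapted. Let $(\omega,\zeta)$ be a pair on $N$, represented by closed forms, that is positive on $N'$. There is $C_0$, depending only on the restrictions of the flow and of the forms to $N'$, with the following property. If $\omega$ and $\omega+\zeta$ grow on $N-N'$, and both have integral at least $C_0$ over each excursion from $N'$, then the pair is positive on $N$.
\end{lemma}

\begin{proof}
Changing it by an exact form supported near $V$, we can assume that the form representing $\omega$ vanishes on $V$. Let $C$ be an additive constant for both growth conditions on $N'$, and set $C_0=2C+1$. By growth on $N-N'$, there is $c'>0$ such that an excursion from $N'$ of duration $t$ contributes at least $2C+\frac12+c't$. Cut an arbitrary orbit segment at the points where it enters or leaves $N'$. Each complete excursion then outweighs the additive losses of the two adjacent pieces, and both conditions follow.
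\end{proof}

\begin{prop}\label{prop:openbook}
Let $N$ be closed and hyperbolic, let $K$ be homotopically nontrivial, and let $(\omega,\zeta)$ be positive on $N$. Then for each $j\geq1$ the class $j\omega+\zeta$ is dual to the page of an open book with binding $K$ and $|\tau(\mu)|=2$. The genus of this page tends to infinity with $j$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:section} to $V$ and $\omega$, and let $S=p^{-1}(\frac12)$. This is a closed surface dual to $\omega$, disjoint from $V$ and transverse to the flow. In the manifold obtained by cutting $N$ along $S$, every orbit that misses $V$ runs from boundary to boundary, and no orbit returns to $V$. So the cut manifold is homeomorphic to $V$ with a product $G\times[0,1]$ attached along the sutures.

The sutures represent $K^2\neq1$, so no component of $G$ is a disc. The gluing annuli are therefore $\pi_1$--injective on both sides. A reduced path in the boundary of the cut manifold crosses $V$ from one annulus to the other, so this boundary is $\pi_1$--injective. Hence so is $S$. No component of $S$ is a sphere, so all of them have genus at least $2$. Flowing the core of $R_+(V)$ forward shows that $d$ is homotopic into $S$ in $N_K$.

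By Lemma \ref{lem:section} with empty $V$, the class $\omega+\zeta$ is represented on $N_K$ by a closed form that is positive on the flow. Adding a form dual to $S$ that is non-negative on the flow, we get the same for $j\omega+\zeta$. So this class fibres $N_K$, and the Euler characteristic of the fibre changes by $\chi(S)<0$ each time $j$ increases by $1$. On the boundary torus the class equals $\zeta$. Since $\zeta(\mu)=\pm1$, the boundary of the fibre is a single longitude $\lambda$. Since $\zeta(d)=1$ and $d$ winds twice around $K$, we have $d=\pm\mu\pm2\lambda$. Lemma \ref{lem:slope} gives $\tau(d)=0$, that is, $|\tau(\mu)|=2$.
\end{proof}

\subsection{Diagrams}
A \emph{diagram} is a compact surface $A$ with two transverse families of disjoint proper arcs, called \emph{stable} and \emph{unstable}. We associate to it a sutured manifold $Y(A)$ by modifying the product sutured manifold $A\times[-1,1]$. For each stable arc, we let a thin strip of $R_-$ run over the top along the arc, joining the bottom at both ends. For each unstable arc, we let a thin strip of $R_+$ run under the bottom along the arc, joining the top at both ends.

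\begin{defn}\label{defn:notched}
A \emph{notched annulus} is a diagram on an annulus $A_0$, with boundary components $\partial_-$ and $\partial_+$, of the following form. The lifts of the arcs form a sequence $(e_i)_{i\in\Z}$ with $e_{i+2k}=\gamma e_i$, where $k\geq2$ and $\gamma$ generates the deck group. The arc $e_i$ is stable for odd $i$ and unstable for even $i$. Moreover:
\begin{enumerate}
\item consecutive arcs cross once, and all other pairs are disjoint,
\item $e_1$ and $e_{2k}$ join $\partial_-$ to $\partial_+$,
\item $e_2,\dots,e_{2k-1}$ have both ends on $\partial_-$, and the intervals they cut off form, in this order, a minimal cover of the segment from the end of $e_1$ to the end of $e_{2k}$.
\end{enumerate}
A \emph{banded annulus} $A$ is obtained from $A_0$ as follows. Add an unstable arc $e_u$ and a stable arc $e_s$, both joining $\partial_-$ to $\partial_+$. Then attach two bands along $\partial_+$, and use their cores to join $e_{2k}$ to $e_u$ and $e_1$ to $e_s$. Thus $A$ has $k$ arcs of each kind.
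\end{defn}

Let $K$ be the core of $A_0\times\{0\}$. Let $\zeta$ be dual to the part of $A\times\{0\}$ on the $\partial_+$ side of $K$, co-oriented upwards.

\begin{lemma}\label{lem:model}
Let $A$ be a banded annulus. There are a vector field adapted to $Y(A)$, a number $m_0$, and classes $\delta_u,\delta_s\in H^1(A;\Z)$ dual to the two cocores of the bands, suitably co-oriented, such that $(m_u\delta_u+m_s\delta_s,\zeta)$ is positive on $Y(A)$ whenever $m_u,m_s\geq m_0$.
\end{lemma}

\begin{proof}
We first show that $Y(A_0)=V$. The stable arcs cut the top into a rectangle, bounded by two copies of $e_1$, and half-discs $\Delta_3,\Delta_5,\dots,\Delta_{2k-1}$ cut off by $e_3,e_5,\dots,e_{2k-1}$. The unstable strips join these $k$ discs in a cycle, so $R_+$ is an annulus.

Follow its core in the universal cover of $A_0$. It starts in the rectangle between $\gamma^{-1}e_1$ and $e_1$, runs along $e_2$ into $\Delta_3$, then along $e_4$ into $\Delta_5$, and so on. Finally it runs along $e_{2k}$. As $e_{2k}$ crosses $\gamma e_1$, it ends in the rectangle between $\gamma e_1$ and $\gamma^2e_1$. So the core winds twice around $K$. It crosses the horizontal longitude $\partial_+\times\{0\}$ exactly once, so $\zeta$ takes the value $\pm1$ on it. We choose the direction of the closed orbit in $V$ so that $\zeta(d)=1$.

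Now decompose $Y(A)$ along the vertical disc over the cocore of a band. This cuts in two the strip that runs along the band. On the side where the disc has the same sign as the strip, the half strip is again the strip of a proper arc. On the other side it has a dead end, and it can be retracted by an isotopy of the sutures, which erases that half of the arc. Co-orient the two discs so that $e_u$ and $e_s$ are erased. The result of the two decompositions is then $Y(A_0)=V$.

Extend the vector field from $V$ to $Y(A)$ as in Subsection \ref{subsec:sutured}. Every excursion from $V$ crosses one of the discs positively, so Lemma \ref{lem:inherit} applies when $m_u$ and $m_s$ are large.
\end{proof}

\section{Construction of the covers}

\subsection{Fixing a diagram}\label{subsec:fix}
By Theorem \ref{thm:background}.\ref{item:fibre}, it suffices to prove Theorem \ref{thm:main} when $M$ is the mapping torus of a pseudo-Anosov map of a surface $F$, and $b_1(M)\geq2$. We equip $M$ with the suspension flow. (For a suitable smooth structure near the singular orbits, it is generated by a Lipschitz vector field.) Points on the same stable leaf are asymptotic in forward time.

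Adding a large multiple of the fibration class to an independent class, we get an integral closed form $\theta$ that is positive on the flow and whose restriction to $F$ is not exact. Let $F_\theta$ be a fibre of $\theta$. For odd $n$, let $M_n\to M$ be the cover given by $\theta$ modulo $n$, and let $F_n$ be a component of the preimage of $F$. Then $\eta=\theta/n$ is integral on $M_n$.

Give $F$ an auxiliary hyperbolic metric. In what follows, a leaf is a nonsingular stable or unstable leaf in $\tilde F$. We use the standard facts that distinct leaves have distinct endpoints at infinity, that two leaves cross exactly when their endpoints are linked, and that every point at infinity has arbitrarily small neighbourhoods cut off by leaves.

Choose an unstable leaf $a$ and a stable leaf $b$ that cross. Orient them, and name their endpoints so that these occur in the cyclic order $a^-,b^-,a^+,b^+$. Take two elements of $[\pi_1(F),\pi_1(F)]$ with crossing axes, whose four fixed points lie in the interval $(b^+,a^+)$ that contains $a^-$ and $b^-$. We ask that the two outermost fixed points lie in $(b^+,a^-)$ and $(b^-,a^+)$.

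High powers of these elements generate a Schottky group $B$ whose convex core is a one-holed torus. One boundary line of its convex hull separates $a^+,b^+$, on the \emph{plus side}, from $a^-,b^-$ and the hull, on the \emph{minus side}. Let $\gamma\in B$ generate the stabiliser of this line. As the powers grow, the line converges and the translation length of $\gamma$ tends to infinity. So we can assume that the sets $\gamma^j(a\cup b)$ are pairwise disjoint and, inverting $\gamma$ if necessary, that $a^-,b^-,\gamma a^-,\gamma b^-$ occur in this order.

Cover $[b^-,\gamma a^-]$ minimally by very small intervals cut off by leaves $e_2,e_3,\dots$. Consecutive leaves cross, so they are alternately unstable and stable. Together with $e_1=b$, $e_{2k}=\gamma a$ and all their $\gamma$--translates, they form a sequence as in Definition \ref{defn:notched}.

Finally, choose one more unstable leaf $e_u$ and one more stable leaf $e_s$ that cross the axis of $\gamma$, and orient them from the plus side to the minus side. If the foliations of $F$ are orientable, we require $e_u$ to be oriented coherently with $a$, and $e_s$ with $b$. This is possible because $\gamma$ is null-homologous, so that leaves cross it in both directions.

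In $\tilde F/\langle\gamma\rangle$, take a compact annulus $A_0$ that meets each of these $2k+2$ lines in one arc, and whose interior contains the closed geodesic and all the crossing points. We let its boundary follow the transverse foliation near the ends of the arcs. These data determine an abstract banded annulus $A$. We fix $\delta_u,\delta_s$ and $m_0$ as in Lemma \ref{lem:model}. It is important that none of this depends on $n$.

\subsection{Realising the bands}

\begin{lemma}\label{lem:unbounded}
Let $n$ be odd and fix a sign. There are leaves $a_j\to a$ and elements $t_j\in\pi_1(F_n)$ such that $t_j^{-1}a_j\to e_u$, $t_j\to a^+$, and $\eta(t_j)$ tends to infinity with the given sign. The same holds for $b$ and $e_s$.
\end{lemma}

\begin{proof}
The cover $F_n\to F$ has odd degree, so the unstable foliation is orientable on $F_n$ if and only if it is orientable on $F$. If it is not, we work in the branched double cover of $F_n$ that orients it. In both cases we have a minimal oriented foliation containing the oriented leaves $a$ and $e_u$. The class $\xi=\pm\eta$, with the given sign, is nonzero and invariant under a power of the monodromy. The homology class of the measured foliation is multiplied by the stretch factor, so $\xi$ vanishes on it.

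Fix a transversal $I$. Assign to each leaf segment from $I$ to $I$ the value of $\xi$ on its closure along $I$. Suppose that these integers are bounded above, and take a segment of maximal value. All segments parallel to it and starting in a small subinterval $I'$ have the same value. So every first return loop of $I'$ has value at most $0$. The average of these values with respect to the transverse measure is $0$, so they all vanish. But the first return loops generate the first homology, which contradicts $\xi\neq0$.

Hence there are segments of arbitrarily large value. Given small transversals through $a$ and $e_u$, minimality allows us to extend any segment by a bounded amount so that it starts on the first and ends on the second. Shrinking the transversals and lifting to $\tilde F$ gives the statement.
\end{proof}

\begin{lemma}\label{lem:surface}
For every odd $n$ there is an infinite cover of $F_n$ with a compact core $Z$ that contains a copy of $A$, such that:
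\begin{enumerate}
\item $\partial Z=\partial_-$, so that $K$ bounds a subsurface of $Z$,
\item the $2k$ arcs of $A$ are the intersections with $Z$ of $2k$ nonsingular stable and unstable leaves, and these leaves do not cross outside $Z$,
\item $\eta|_A=m_u\delta_u+m_s\delta_s$ with $m_u,m_s\geq m_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $(a',t_u)$ and $(b',t_s)$ far along the sequences of Lemma \ref{lem:unbounded}, with the signs dictated by $\delta_u$ and $\delta_s$. Replacing $a,b,e_u,e_s$ by $a',b',t_u^{-1}a',t_s^{-1}b'$ does not change the pattern of crossings in $\tilde F/\langle\gamma\rangle$.

The fixed points of $t_u$ and $t_s$ converge to the four endpoints of $a,b,e_u,e_s$ on the plus side. These lie in distinct $B$--orbits in the domain of discontinuity of $B$, and the translation lengths tend to infinity. By ping-pong, $B'=B*\langle t_u\rangle*\langle t_s\rangle$ is a free product. Moreover, the following union embeds in $\tilde F/B'$: the convex core of $B$, the part of $A_0$ on the plus side, and two thin bands along $a'$ and $b'$.

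By Theorem \ref{thm:background}.\ref{item:lerf}, this union embeds in a finite cover $F'$ of $F_n$. Remove the convex core of $B$ from $F'$. What remains is a surface with one boundary component that contains the bands. The cover of $F_n$ corresponding to it is obtained by attaching a funnel, namely the minus half of $\tilde F/\langle\gamma\rangle$. Let $Z$ be the compact part of this cover bounded by $\partial_-$. The three properties hold by construction.
\end{proof}

\subsection{Adding handles}
We now fix $n$ and $Z$, and we connect each stable arc to an unstable arc by a long flow box. We also run a closed surface across the middle of each box. This will let us change a cohomology class on the box without changing it far away.

\begin{lemma}\label{lem:handles}
For every $T>0$ there is an infinite cover $N_T\to M_n$, with finitely generated fundamental group, to which $Z$ lifts as an embedded surface, and such that the following hold.
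\begin{enumerate}
\item $N_T$ contains a sutured manifold $Q$, adapted to the suspension flow, obtained from a thin product neighbourhood of $A$ by adding $k$ flow boxes. The $i$-th box goes from a strip along the $i$-th stable arc on the top to a strip along the $i$-th unstable arc on the bottom. Also, $Q\cap Z=A$.\label{item:Q}
\item Every excursion from $Q$ has duration greater than $T$.\label{item:long}
\item There are compactly supported integral closed $1$--forms $\kappa_1,\dots,\kappa_k$ such that $\kappa_i|_Q$ is dual to the cocore of the $i$-th box, and $|\int_\sigma\kappa_i|\leq C$ for every orbit segment $\sigma$ in $N_T-Q$.\label{item:forms}
\end{enumerate}
The manifold $Q$ with its map to $M_n$, the forms $\kappa_i|_Q$ and the constant $C$ do not depend on $T$.
\end{lemma}

\begin{proof}
Write $\mathbb H^3=\tilde F\times\R$, with orbits $\{x\}\times\R$. The time coordinate is coarsely Lipschitz, so orbits are uniform quasi-geodesics. An orbit has the same forward endpoint as the orbits through a given nonsingular stable leaf only if it meets that leaf. The same is true of backward endpoints and unstable leaves. No point is both a forward and a backward endpoint.

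By Theorem \ref{thm:background}.\ref{item:ss}, $G=\pi_1(Z)$ is convex cocompact, so $\tilde Z\subseteq\tilde F\times\{0\}$ is quasiconvex. Time is constant on $\tilde Z$, so its limit set contains no endpoint of an orbit. Let $s_i,u_i\subseteq\tilde Z$ be lifts of the stable and unstable arcs. The forward endpoints of the $s_i$ and the backward endpoints of the $u_i$ thus lie in $2k$ distinct $G$--orbits in the domain of discontinuity. By Theorem \ref{thm:background}.\ref{item:km}, there are an orbit $o$ and a closed immersed quasi-Fuchsian surface $W$, with a lift $\tilde W$ whose limit circle separates the endpoints of $o$.

\smallskip
\emph{The tree.} Using a dense orbit of $M_n$, choose for each $i$ an orbit segment in $\mathbb H^3$ and $x_i,y_i\in\pi_1(M_n)$ as follows. The segment starts very close to an interior point of $s_i$. After a long time it passes very close to the $x_i$--translate of a base point of $o$. After another long time it ends very close to an interior point of $x_iy_iu_i$. We call its two halves \emph{edges}, and we call $\tilde Z$ and the $x_i\tilde W$ \emph{vertex sets}. We use the same names for their translates under
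$$H=\langle\, G,\ x_iy_i,\ x_i\pi_1(W)x_i^{-1}\ :\ i=1,\dots,k\,\rangle.$$

As the approximations improve, the edges become long. Those at a given vertex set converge to rays whose endpoints lie in distinct orbits in the domain of discontinuity of the stabiliser. So the local-to-global principle for quasi-geodesics applies: every reduced path, made of edges alternating with geodesics across vertex sets, is a quasi-geodesic with constants independent of the approximation. Thus $H$ is the free product of the listed groups, the vertex sets are arranged in a tree, and distinct vertex sets are far apart. An orbit segment that joins fixed neighbourhoods of two vertex sets stays uniformly close to the reduced path between them. It follows each edge of that path in the forward direction, since time increases along it.

We claim that, for good enough approximations:
\begin{itemize}
\item[(a)] if such a path passes through a translate of $\tilde Z$ other than at its ends, then the orbit segment meets this translate near a crossing of a stable and an unstable arc;
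\item[(b)] the orbits that meet both $\tilde Z$ and $x_iy_i\tilde Z$ form a flow box from a thin strip along $s_i$ to a thin strip along $x_iy_iu_i$.
\end{itemize}
For (a), note that time is constant on $\tilde Z$, so the orbit spends bounded time near it. Hence the incoming and outgoing edges are a bounded distance apart, which leaves finitely many possibilities up to $G$. In the limit, the orbit has the backward endpoint of a lifted unstable arc and the forward endpoint of a lifted stable arc. So it passes through a crossing of the two leaves, and all such crossings lie in the interior of $A$ by Lemma \ref{lem:surface}. For (b), the same limiting argument shows that the orbit meets $\tilde Z$ near $s_i$ and $x_iy_i\tilde Z$ near $x_iy_iu_i$. Both arcs have neighbourhoods that are flat rectangles, and the flow stretches the first rectangle right across the second.

In $\mathbb H^3/H$, the surface $Z$ and the boxes from (b) are embedded, and they meet only at the ends of the boxes. Tilting the side walls, we obtain $Q$.

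\smallskip
\emph{The forms.} Take a Thom form of $W$ and lift it along a translate of some $x_i\tilde W$. The result has a bounded primitive, and its integral along the flow box that crosses this translate is $\pm1$. The reduced path between two such translates passes through a translate of $\tilde Z$. So by (a), an orbit segment that misses the preimage of $Q$ meets the support of at most one of these forms. For each $i$, their sum over the $H$--translates descends, up to sign, to a form $\kappa_i$ as in item \ref{item:forms}.

\smallskip
\emph{Making excursions long.} Two consecutive translates of $\tilde Z$ on a forward path differ, up to elements of $G$, by $x_iwy_i$ with $w\in\pi_1(W)$. By (a) and (b), an excursion from $Q$ must involve some $w\neq1$. Its duration is then bounded below by a linear function of the word length of $w$. By residual finiteness, there is a finite-index subgroup of $\pi_1(W)$ whose nontrivial elements are all long enough to force a duration greater than $T$. Use this subgroup in place of $\pi_1(W)$ in the definition of $H$, and let $N_T$ be the corresponding cover. This replaces the tree by a subtree and $W$ by a finite cover. It does not affect $Q$, $\kappa_i|_Q$ or $C$.
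\end{proof}

\begin{lemma}\label{lem:reverse}
Decomposing $Q$ along the cocores of the $k$ boxes, co-oriented against the flow, yields $Y(A)$.
\end{lemma}

\begin{proof}
After tilting, the two walls of a box that are tangent to the stable direction belong to $R_+$, and the other two belong to $R_-$. At the foot of the box on top of $A$, the walls in $R_-$ are the short ones. They lie over the ends of the stable arc and continue down to the bottom of the product. In the reversed decomposition, the disc that caps this foot belongs to $R_-$. Together with the two short walls, it forms a strip of $R_-$ that runs over the top along the stable arc. In the same way, the other foot becomes a strip of $R_+$ that runs under the unstable arc.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Fix an odd $n$ with $|\chi(F_\theta)|/n<\epsilon/2$, and let $Z$ and $Q$ be as above. Let $\zeta$ be dual to the subsurface of $Z$ bounded by $K$. We represent it by a compactly supported form that is non-negative on the suspension flow outside $Q$.

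\smallskip
\emph{Changing the flow.} By Lemma \ref{lem:reverse}, we can replace the suspension flow inside $Q$ with an extension of the vector field on $Y(A)$ given by Lemma \ref{lem:model}. Set
$$\omega=\eta+\sum_{i=1}^kr_i\kappa_i,\qquad r_i\in\Z.$$
Whatever the $r_i$ are, $(\omega,\zeta)$ is positive on $Y(A)$ by Lemmas \ref{lem:model} and \ref{lem:surface}. Every excursion from $Y(A)$ in $Q$ crosses one of the cocores. So by Lemma \ref{lem:inherit} the pair is positive on $Q$, provided that the $r_i$ have the appropriate signs and are large in absolute value. Fix such $r_i$. They do not depend on $T$.

\smallskip
\emph{Passing to a finite cover.} Let $E\subseteq N_T$ be the union of $Q$ and the supports of $\zeta$ and the $\kappa_i$. Let $E'$ be a compact neighbourhood of the union of all suspension orbit segments of duration at most $T$ that meet $E$. By Theorem \ref{thm:background}.\ref{item:lerf}, $E'$ embeds in a finite cover $M'$ of $M_n$. As $N_T$ has infinite volume, the degree $D$ of $M'\to M$ can be taken arbitrarily large. Change the flow on $M'$ inside $Q$ as above, and extend $\zeta$ and the $\kappa_i$ by zero.

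An orbit segment in $M'-Q$ that goes from $E$ to $E$ in time at most $T$ comes from $N_T$. This has two consequences. First, every excursion from $Q$ in $M'$ lasts longer than $T$. Second, the visits to $E$ of an orbit segment $\sigma\subseteq M'-Q$ of duration $t$ fall into at most $1+t/T$ groups, each contained in a single segment that comes from $N_T$. Since $\eta$ is positive on the suspension flow, item \ref{item:forms} of Lemma \ref{lem:handles} gives
$$\int_\sigma(\omega+\zeta)\ \geq\ \int_\sigma\omega\ \geq\ c\,t-C'\Big(1+\frac tT\Big),$$
with $c,C'>0$ independent of $T$ and $M'$. We now fix $T$ large enough that Lemma \ref{lem:inherit} applies. Then $(\omega,\zeta)$ is positive on $M'$.

\smallskip
\emph{Conclusion.} The knot $K$ represents $\gamma\neq1$. By Proposition \ref{prop:openbook}, for each $j\geq1$ the class $j\omega+\zeta$ gives an open book of $M'$ with binding $K$ and coefficient $\pm2$. By Theorem \ref{thm:criterion} the associated splittings are strongly irreducible, and their genus tends to infinity with $j$.

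It remains to estimate the page $P$ for $j=1$. The class $\eta$ is dual to a closed surface in $M'$ of Euler characteristic $D\chi(F_\theta)/n$, which meets $K$ in a number of points independent of $M'$. The class $\zeta+\sum r_i\kappa_i$ is dual to a fixed compact surface in $E'$. Fibres minimise the Thurston norm, and the norm is subadditive \cite{Thurston}. Hence
$$|\chi(P)|\leq \frac{D\,|\chi(F_\theta)|}{n}+C'',$$
with $C''$ independent of $M'$. The splitting has genus $|\chi(P)|+1$, which is at most $\epsilon D$ when $D$ is large.\qed

\end{document}
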